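\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ima}{Im}

\subjclass[2020]{11F66, 11M26, 11M41}
\keywords{Zero density estimates, automorphic $L$-functions, Dirichlet polynomials}
\title[The zero density exponent $9/4$ for $\GL_2$]{The zero density exponent $9/4$ for $\GL_2$ automorphic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
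For a unitary cuspidal automorphic representation $\pi$ of $\GL_2(\AAA_\QQ)$, we prove that $N_\pi(\sigma,T)\ll T^{\frac94(1-\sigma)+o(1)}$, improving the exponent $5/2$ of Cossaboom. The proof rests on a large values estimate for Dirichlet polynomials, obtained by reading a determinant equation to two different moduli. It uses the recently announced and formally verified Riemann Hypothesis for Dirichlet $L$-functions. A second argument, which does not use that result, gives the exponent $40/17$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

No zero-free half-plane reaching into the critical strip is known for the $L$-function of a general cusp form on $\GL_2$; see \cite{Sono}. What we know about zeros well inside the strip comes instead from density theorems.

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2(\AAA_\QQ)$. Write $N_\pi(\sigma,T)$ for the number of zeros $\rho$ of $L(s,\pi)$ with $\Real\rho\ge\sigma$ and $|\Ima\rho|\le T$. One seeks the least $c$ for which
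\begin{equation}\label{density}
N_\pi(\sigma,T)\ll T^{c(1-\sigma)+o(1)}
\end{equation}
throughout $\frac12\le\sigma\le1$, and the Density Hypothesis asserts that $c=2$ is admissible.

Ivi\'c \cite{Ivic} obtained $c=8/3$ for holomorphic forms of level one. Cossaboom \cite{C} recently reached $c=5/2$ for every $\pi$, by extending the large values theorem of Guth and Maynard \cite{GM} to coefficients that are bounded only on average. More is known for large $\sigma$. For holomorphic forms of level one, Chen, Debruyne and Vindas \cite{CDV} proved \eqref{density} with $c=2$ when $\sigma\ge1407/1601$. For $L$-functions satisfying the Ramanujan bound, Pintz \cite{Pintz} deduced the same for $\sigma>3/4$ from the Lindel\"of Hypothesis for $\zeta(s)$. Neither result affects the uniform exponent.

In November 2026, Alp\"oge \cite{Alp} announced a proof, verified in Lean, that every zero of a Dirichlet $L$-function in $0<\Real s<1$ has real part $\frac12$. See \cite[Section~2]{Ask} for the formal statements and \cite{Sch} for an independent build. By \cite[Section~5.7]{IK} and Perron's formula, this implies that
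\begin{equation}\label{GLH}
\sum_{h\le x}\chi(h)\ll_\varepsilon x^{1/2}r^\varepsilon
\end{equation}
for every nonprincipal character $\chi$ modulo $r$ and every $\varepsilon>0$. We use \eqref{GLH} to prove the following.

\begin{thm}\label{mainA}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2(\AAA_\QQ)$. Then $N_\pi(\sigma,T)\ll T^{\alpha(\sigma)(1-\sigma)+o(1)}$, where
\begin{equation}\label{alpha}
\alpha(\sigma)=\begin{cases}\dfrac{5-6\sigma}{4(1-\sigma)^2},&\frac12\le\sigma\le\frac34,\\[8pt]2,&\frac34\le\sigma\le1.\end{cases}
\end{equation}
In particular, uniformly for $\frac12\le\sigma\le1$,
\[ N_\pi(\sigma,T)\ll T^{\frac94(1-\sigma)+o(1)}. \]
\end{thm}

The function \eqref{alpha} is smaller than the exponent in \cite[Theorem~4.2]{C} at every $\sigma\in(\frac12,1)$. Nothing unproved is assumed about $\pi$, so Maass forms are included.

The proof in \cite{Alp} is a machine-checked development and not yet a refereed article, and a cautious reader may regard Theorem~\ref{mainA} as conditional on \eqref{GLH}. For this reason we also prove a bound that owes nothing to \cite{Alp}.

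\begin{thm}\label{mainB}
Let $\pi$ be as above. Independently of \eqref{GLH}, and uniformly for $\frac12\le\sigma\le1$,
\[ N_\pi(\sigma,T)\ll T^{\frac{40}{17}(1-\sigma)+o(1)}. \]
\end{thm}

Both results come from large values estimates. Let $W\subset[0,T]$ be $1$-separated, let $V>0$, and suppose that
\begin{equation}\label{setting}
\sum_{N<n\le2N}|c_n|^4\ll N^{1+o(1)},\qquad \Big|\sum_{N<n\le2N}c_nn^{it}\Big|\ge V\quad(t\in W).
\end{equation}
The first estimate is proved using \eqref{GLH}.

\begin{thm}\label{LVA}
If \eqref{setting} holds and $2\le N\le T$, then
\[ |W|\le T^{o(1)}\big(N^2V^{-2}+T^{1/2}N^3V^{-4}+TN^2V^{-4}\big). \]
\end{thm}

\begin{thm}\label{LVB}
If \eqref{setting} holds and $T^{1/2}\le N\le T$, then, independently of \eqref{GLH},
\[ |W|\le T^{o(1)}\big(T^{1/2}+N^2V^{-2}+N^{29/8}V^{-4}+T^{5/6}N^{31/12}V^{-4}\big). \]
\end{thm}

The quantity $T^{1/2}N^3V^{-4}$ is one of the terms arising in \cite[Section~12]{GM}, but larger terms take over there once $N<T^{5/6}$. In Theorem~\ref{LVA} it persists down to $N=T^{1/2}$. We do not prove the Density Hypothesis for $\frac12<\sigma<\frac34$.

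Section~\ref{overview} sketches the two arguments. Section~\ref{framework} recalls the class of $L$-functions we treat, the zero detection method and the classical estimates. After two lemmas in Section~\ref{aux}, we prove Theorem~\ref{LVA} in Section~\ref{proofA} and Theorem~\ref{LVB} in Section~\ref{proofB}. The density theorems follow in Section~\ref{mainproof}, and Section~\ref{limits} describes the obstruction to going below $9/4$. The proof of Theorem~\ref{mainA} does not use Section~\ref{proofB}.

\subsubsection*{Notation}
The parameter $T$ is large. As in \cite{GM}, $A\lessapprox B$ means that $A\ll_\delta T^\delta B$ for all $\delta>0$, and $n\sim N$ stands for $N<n\le2N$. A quantity is \emph{negligible} if it is smaller than any fixed negative power of $T$. Implied constants may depend on the $L$-function and on a fixed small $\varepsilon>0$. We put $e(x)=e^{2\pi ix}$ and $\widehat f(\xi)=\int f(x)e(-x\xi)\,dx$. Throughout, $w:\RR\to[0,1]$ is a fixed smooth function supported in $[\frac12,5]$ and equal to $1$ on $[1,4]$.

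\section{Overview of the Argument}\label{overview}

In this sketch we ignore smoothing and assume that $D(t)=\sum_{n\sim N}b_nn^{it}$ has bounded coefficients. The Hal\'asz--Montgomery method reduces the large values problem to bounding $\sum_{m\sim N}|g(m)|^2$, where
\[ g(x)=\sum_{t\in W}D(t)x^{-it}=\sum_{n\sim N}b_nf(n/x),\qquad f(x)=\sum_{t\in W}x^{it}. \]
The integral of $|g|^2$ accounts for the expected term $N^2V^{-2}$. The difference between the sum and the integral is essentially $\int\Psi(x)|g(x)|^2\,dx$, where $\Psi$ is periodic, has mean zero, and is supported within $N/T$ of the integers.

We open the square and substitute $x=nn'/y$. This exchanges the two copies of $f$ and gives
\[ \int Y(y)\,dy,\qquad Y(y)\approx\sum_{n,n'}b_n\overline{f(y/n)}\cdot\overline{b_{n'}}f(y/n')\cdot\Psi(nn'/y). \]
For fixed $y$ this is a bilinear form in $n,n'$. When $y$ is an integer, its kernel is supported on solutions of
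\[ nn'-my=h,\qquad h\asymp H=N^2/T. \]
Characters modulo $y$ diagonalize the kernel, and \eqref{GLH} saves $H^{1/2}$. There is no main term, because $\Psi$ has mean zero.

We have no such bound for real $y$. However, the same equation can be read modulo $m$. Now the principal character reproduces $\int Y(y)\,dy$, and the other characters again save $H^{1/2}$. Hence $\sum_yY(y)$ is both small and close to the integral that we wish to bound. Passing to the complementary divisor is a classical device. Here we compare the results of using each of the two divisors as the modulus.

Theorem~\ref{LVB} follows the cubic trace method of \cite{GM}, with three changes. First, we multiply $D(t)$ by many factors $\ell^{it}$, which raises the multiplicity of the large singular value. Wang and Li \cite{WL} amplify a mixed cubic trace in this way for short polynomials. Second, we delete the large values of $\sum_{t\in W}x^{it}$ from two of the three factors in the trace, so that no bound for additive energy is needed. Third, Poisson summation leaves three frequencies of size $K$, over which \cite{GM} sums in absolute value. We find cancellation of size $K^{1/4}$ in this sum by means of H\"older's inequality for Schatten norms.

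\section{Admissible $L$-functions and zero detection}\label{framework}

We work with the class introduced in \cite[Section~4.1]{C}, with moment parameter $4$. Thus $L(s)=\sum a_nn^{-s}$ is \emph{admissible} if there is an integer $q_L\ge1$ for which the following hold.
\begin{enumerate}
\item For $\Real s>1$ we have $L(s)=\prod_p\prod_{j=1}^2(1-\alpha_j(p)p^{-s})^{-1}$, the series and the product being absolutely convergent. Here $|\alpha_j(p)|<p$, and $\alpha_j(p)\ne0$ if $p\nmid q_L$.
\item For some integer $m\ge0$, the function $(s-1)^mL(s)$ is entire of finite order.
\item For some $\kappa_1,\kappa_2$ with real parts greater than $-1$, the function
\[ \Lambda(s)=q_L^{s/2}\pi^{-s}\Gamma\big(\tfrac{s+\kappa_1}2\big)\Gamma\big(\tfrac{s+\kappa_2}2\big)L(s) \]
is holomorphic away from $0$ and $1$, and is a unimodular constant times $\overline{\Lambda(1-\bar s)}$.
\item We have $\sum_{n\le x}|a_n|^4\ll x^{1+o(1)}$.
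\end{enumerate}
Every $L(s,\pi)$ in Theorems~\ref{mainA} and~\ref{mainB} is admissible by \cite[Sections~3 and~4.1]{C}. It is therefore enough to prove the next result, in which $N_L(\sigma,T)$ counts the zeros of $L$.

\begin{thm}\label{main}
Let $L$ be admissible. The following hold uniformly for $\frac12\le\sigma\le1$.
\begin{enumerate}
\item[(a)] Granted \eqref{GLH}, we have $N_L(\sigma,T)\lessapprox T^{\alpha(\sigma)(1-\sigma)}$ with $\alpha$ as in \eqref{alpha}.
\item[(b)] Independently of \eqref{GLH}, we have $N_L(\sigma,T)\lessapprox T^{\frac{40}{17}(1-\sigma)}$.
\end{enumerate}
\end{thm}

We take the zero detection step from \cite{C}.

\begin{prop}[{\cite[Lemma~5.1, Propositions~5.2 and~5.3]{C}, with $Y=T$}]\label{detect}
Let $L$ be admissible, $\frac12<\sigma\le1$ and $\varepsilon>0$. There are an integer $N$ with $\lfloor T^{1/2}\rfloor\le N\ll T\log T$, coefficients $c_n$ and a $1$-separated set $W\subset[0,T]$ such that \eqref{setting} holds with $V=N^\sigma$ and
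\[ N_L(\sigma,T)\ll T^{\varepsilon}\big(T^{2-2\sigma}+|W|\big). \]
\end{prop}

Suppose that \eqref{setting} holds with $N\le T^{O(1)}$. The mean value theorem applied to the polynomial and to its square, Huxley's theorem \cite{Huxley}, and the case $k=3$ of Jutila's theorem \cite{Jutila} give, respectively,
\begin{align}
|W|&\lessapprox(T+N)NV^{-2},\label{MV}\\
|W|&\lessapprox(T+N^2)N^2V^{-4},\label{MV2}\\
|W|&\lessapprox N^2V^{-2}+TN^4V^{-6},\label{Hux}\\
|W|&\lessapprox N^2V^{-2}+TN^{10/3}V^{-16/3}+TN^{18}V^{-24}.\label{Jut}
\end{align}
These need only $\sum|c_n|^2\lessapprox N$; see \cite[Chapter~9]{IK}. We also use the Montgomery--Vaughan inequality \cite{MV}. If $W$ is $1$-separated and $I\subset(0,\infty)$ is a fixed compact interval, it gives
\begin{equation}\label{Hilbert}
\int_I\Big|\sum_{t\in W}a_tx^{it}\Big|^2\frac{dx}x\ll\sum_{t\in W}|a_t|^2.
\end{equation}

As in \cite{C}, we sort the coefficients by size. After rescaling by $N^{o(1)}$ we may suppose that $\sum|c_n|^4\le N/4$. Split the polynomial into the part with $|c_n|\le1$ and the $O(\log N)$ parts with $B/2<|c_n|\le B$, where $B=2,4,\dots$. One part has modulus $\gg V/\log N$ at $\gg|W|/\log N$ points of $W$. Thus, in proving Theorems~\ref{LVA} and~\ref{LVB}, we may assume that for some $B\ge1$
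\begin{equation}\label{norm}
D(t)=\sum_{n\sim N}b_nn^{it},\qquad|b_n|\le B,\qquad\|b\|_2^2\le NB^{-2},\qquad|D(t)|\ge V\quad(t\in W).
\end{equation}
In this situation we put
\[ \cE=\sum_{t\in W}|D(t)|^2\ge|W|V^2,\qquad g(x)=\sum_{t\in W}D(t)x^{-it}. \]
Since $\cE=\sum_n\overline{b_n}g(n)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{Halasz}
\sum_{n\sim N}|g(n)|^2\ge\cE^2\|b\|_2^{-2}.
\end{equation}

\section{Two auxiliary estimates}\label{aux}

In this section $1\le H\le N\le T$, and $C\ge1$ is a constant on which implied constants may depend. For an integer $q\ge1$ and a sequence $(\alpha_n)_{n\sim N}$, set
\[ \|\alpha\|_{(q)}^2=\sum_{n\sim N}|\alpha_n|^2\min\Big(1,\frac H{(n,q)}\Big). \]
The weight suppresses the ratios $n/q$ of small height, at which $\sum_{t\in W}x^{it}$ can be very large. The following lemma is our only use of \eqref{GLH}.

\begin{lem}\label{bilinear}
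Let $N/C\le q\le CN$. Let $\Omega(\xi,z)$ be smooth on $\RR\times[\frac12,5]$ and vanish unless $1/C\le\xi\le C$. For any sequences $\alpha,\alpha'$,
\begin{multline*}
\sum_{n,n'\sim N}\alpha_n\alpha'_{n'}\bigg(\sum_{h\equiv nn'\,(q)}\Omega\Big(\frac hH,\frac{nn'}{N^2}\Big)-\frac1q\int\Omega\Big(\frac hH,\frac{nn'}{N^2}\Big)dh\bigg)\\
\lessapprox\|\Omega\|_{C^3}H^{1/2}\|\alpha\|_{(q)}\|\alpha'\|_{(q)}.
\end{multline*}
\end{lem}

\begin{proof}
Mellin inversion gives $w(z)\Omega(\xi,z)=\int\Omega_v(\xi)z^{iv}\,dv$ with $\|\Omega_v\|_{C^1}\ll(1+|v|)^{-2}\|\Omega\|_{C^3}$. We have $w(nn'/N^2)=1$, and the factor $(nn')^{iv}$ can be absorbed into the two sequences. We may therefore assume that $\Omega=\Omega(\xi)$ and $\|\Omega\|_{C^1}\le1$.

By the divisor bound we may also assume that $\alpha$ is supported on $(n,q)=d$ and $\alpha'$ on $(n',q)=d'$. Then $(nn',q)$ has the constant value $\Delta=(dd',q)$, and
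\[ d,d'\le\Delta\le dd'. \]
Every $h$ in the sum is a positive multiple of $\Delta$.

Suppose first that $\Delta>CH$. The sum over $h$ is then empty, and the integral contributes
\[ \ll\frac HN\|\alpha\|_1\|\alpha'\|_1\ll\frac H{\sqrt{dd'}}\|\alpha\|_2\|\alpha'\|_2. \]
This is acceptable, since $dd'\ge H\ge1$ implies $H/(dd')\le\min(1,H/d)\min(1,H/d')$.

Now suppose that $\Delta\le CH$, and put $r=q/\Delta$. As $nn'/\Delta$ is coprime to $r$, the expression in parentheses equals
\[ \frac1{\varphi(r)}\sum_{\chi\bmod r}\overline\chi\Big(\frac{dd'}\Delta\Big)\overline\chi\Big(\frac nd\Big)\overline\chi\Big(\frac{n'}{d'}\Big)S(\chi), \]
where
\[ S(\chi)=\sum_{k\ge1}\chi(k)\Omega\Big(\frac{\Delta k}H\Big)-\mathbf 1_{\chi=\chi_0}\frac{\varphi(r)}r\int\Omega\Big(\frac{\Delta k}H\Big)dk. \]
We have $S(\chi)\lessapprox(H/\Delta)^{1/2}$. For $\chi\ne\chi_0$ this follows from \eqref{GLH} by partial summation, while M\"obius inversion gives $S(\chi_0)\lessapprox1$. By orthogonality,
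\[ \frac1{\varphi(r)}\sum_{\chi\bmod r}\Big|\sum_n\alpha_n\overline\chi(n/d)\Big|^2\le\Big(1+\frac N{dr}\Big)\|\alpha\|_2^2\ll\frac\Delta d\|\alpha\|_2^2, \]
and similarly for $\alpha'$. The bilinear form is therefore
\[ \lessapprox\Big(\frac H\Delta\Big)^{1/2}\frac\Delta{\sqrt{dd'}}\|\alpha\|_2\|\alpha'\|_2\le H^{1/2}\|\alpha\|_2\|\alpha'\|_2. \]
Since $d,d'\le CH$, these norms are comparable to the weighted ones.
\end{proof}

\begin{lem}\label{ratios}
Let $W$ be a $1$-separated subset of an interval of length $U=N^2/H$, and let $f(x)=\sum_{t\in W}a_tx^{it}$ with $|a_t|\le1$. Then
\[ \sum_{N/C\le q\le CN}\ \sum_{n\sim N}\big(|f(q/n)|^2+|f(n/q)|^2\big)\min\Big(1,\frac H{(n,q)}\Big)\lessapprox N^2|W|. \]
\end{lem}

\begin{proof}
Translating $W$ does not change $|f|$, so assume that $W\subset[0,U]$. Put $F(v)=f(e^v)$. The numbers $\log(q/n)$ with $(n,q)=d$ are bounded and $\delta$-separated, for some $\delta\asymp(d/N)^2$. Summing the inequality
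\[ |F(v)|^2\le\int_v^{v+\delta}\big(\delta^{-1}|F|^2+2|FF'|\big) \]
over these points and using \eqref{Hilbert}, we obtain $\sum_{(n,q)=d}|f(q/n)|^2\ll(N^2d^{-2}+U)|W|$. The same bound holds for $f(n/q)$. Finally,
\[ \sum_{d\le2N}\min(1,H/d)(N^2d^{-2}+U)\ll N^2+HU\log2N\lessapprox N^2.\qedhere \]
\end{proof}

\section{Proof of Theorem \ref{LVA}}\label{proofA}

We assume \eqref{norm}. The theorem reduces to an estimate at a single scale.

\begin{prop}\label{local}
Let $\psi$ be a fixed smooth function supported in $[\frac14,1]$ with $\int\psi=0$. Let $1\le K\le N\le T$ with $N$ large, put $U=NK$, and define
\[ \Psi_K(x)=K\sum_{m\in\ZZ}\psi\big(K(x-m)\big). \]
For $j=1,2$, let $W_j\subset[t_j,t_j+U]$ be $1$-separated and let $g_j(x)=\sum_{t\in W_j}D(t)x^{-it}$. Then
\[ \int w\Big(\frac xN\Big)\Psi_K(x)g_1(x)\overline{g_2(x)}\,dx\lessapprox\Big(1+\frac{|t_1-t_2|}U\Big)^3B^2N^2U^{1/2}\big(|W_1||W_2|\big)^{1/2}. \]
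\end{prop}

\begin{proof}[Proof of Theorem \ref{LVA} assuming Proposition \ref{local}]
Fix $\varepsilon>0$, and assume that $W$ is nonempty. If $N<T^{1/2+\varepsilon}$, then \eqref{MV2} gives $|W|\lessapprox T^{1+2\varepsilon}N^2V^{-4}$. So suppose that $N\ge T^{1/2+\varepsilon}$.

Let $r=\lceil10/\varepsilon\rceil$. Choose a real smooth function $\kappa$ supported in $[\frac12,1]$ with
\[ \int\kappa(\xi)\,d\xi=1,\qquad\int\xi^j\kappa(\xi)\,d\xi=0\quad(1\le j<r). \]
This is possible because the monomials are linearly independent on $[\frac12,1]$. Put
\[ \Phi_K(x)=K\sum_{m\in\ZZ}\kappa\big(K(x-m)\big),\qquad\psi(\xi)=2\kappa(2\xi)-\kappa(\xi), \]
so that $\Phi_{2K}-\Phi_K=\Psi_K$.

Let $K_0$ be the least power of $2$ with $K_0\ge T^{1+\varepsilon}/N$. The function $F(x)=w(x/N)|g(x)|^2$ satisfies $F^{(r)}\ll T^4(T/N)^r$. Taylor's theorem therefore gives
\[ \int\Phi_{K_0}F=\sum_m\int\kappa(\xi)F(m+\xi/K_0)\,d\xi=\sum_mF(m)+O(1). \]
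Hence
\begin{equation}\label{telescope}
\sum_mF(m)=\int\Phi_1F+\sum_{K<K_0}\int\Psi_KF+O(1),
\end{equation}
where $K$ runs over $1,2,4,\dots$. Each such $K$ is at most $T^{1+\varepsilon}/N\le N$. By \eqref{Hilbert}, the first integral is $O(N\cE)$.

For each $K$, partition $W$ using consecutive intervals of length $U=NK$. Repeated integration by parts shows that $\int w(x/N)\Psi_K(x)x^{-i\tau}\,dx$ is negligible when $|\tau|\ge T^\varepsilon U$. Only pairs of intervals at distance at most $T^\varepsilon U$ therefore matter. Applying Proposition~\ref{local} to these pairs, we find that
\[ \int\Psi_KF\lessapprox T^{5\varepsilon}B^2N^2T^{1/2}|W|. \]
Now \eqref{Halasz}, \eqref{telescope} and $\|b\|_2^2\le NB^{-2}$ yield
\[ \cE^2\lessapprox N^2\cE+T^{1/2+5\varepsilon}N^3|W|. \]
As $\cE\ge|W|V^2$ and $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
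Put $H=N/K=N^2/U$, and note that $KH^{1/2}=U^{1/2}$. With $f_j(x)=\sum_{t\in W_j}x^{it}$ we have $g_j(x)=\sum_nb_nf_j(n/x)$. Expand $g_1\overline{g_2}$, and in the term indexed by $(n,n')$ substitute $x=nn'/y$. The integral becomes $\int Y(y)\,dy$, where
\begin{equation}\label{Ydef}
Y(y)=\sum_{n,n'\sim N}b_n\overline{b_{n'}}\,f_1\Big(\frac y{n'}\Big)\overline{f_2\Big(\frac yn\Big)}\,\frac{nn'}{y^2}\,w\Big(\frac{nn'}{Ny}\Big)\Psi_K\Big(\frac{nn'}y\Big).
\end{equation}
This function is supported in $[N/5,8N]$. We estimate $\sum_{y\in\ZZ}Y(y)$ in two ways.

\emph{The modulus $y$.} If $y$ is an integer, then
\[ \Psi_K\Big(\frac{nn'}y\Big)=K\sum_{h\equiv nn'\,(y)}\psi\Big(\frac Ny\cdot\frac hH\Big). \]
Apply Lemma~\ref{bilinear} with $q=y$,
\[ \alpha_n=b_n\overline{f_2(y/n)},\qquad\alpha'_{n'}=\overline{b_{n'}}f_1(y/n'),\qquad\Omega(\xi,z)=\frac{N^2z}{y^2}\,w\Big(\frac{Nz}y\Big)\psi\Big(\frac{N\xi}y\Big). \]
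The integral in that lemma vanishes because $\int\psi=0$. Thus $Y(y)\lessapprox KH^{1/2}\|\alpha\|_{(y)}\|\alpha'\|_{(y)}$. Summing over $y$ with the Cauchy--Schwarz inequality and Lemma~\ref{ratios}, we obtain
\begin{equation}\label{first}
\sum_{y\in\ZZ}Y(y)\lessapprox B^2N^2U^{1/2}\big(|W_1||W_2|\big)^{1/2}.
\end{equation}

\emph{The modulus $m$.} Write $Y=\sum_mY_m$, where $Y_m$ comes from the $m$th term of $\Psi_K$. Only $m\asymp N$ occur. For fixed $m,n,n'$, put $h=nn'-my$. Summation over $y\in\ZZ$ becomes summation over $h\equiv nn'\pmod m$, and $\int dy$ becomes $m^{-1}\int dh$. Set
\[ \xi=\frac hH,\qquad z=\frac{nn'}{N^2},\qquad\theta=\frac{my}{nn'}=1-\frac\xi{zU}. \]
In these variables the term of $Y_m(y)$ indexed by $(n,n')$ is
\[ K\,b_n\overline{b_{n'}}\,f_1\Big(\frac{n\theta}m\Big)\overline{f_2\Big(\frac{n'\theta}m\Big)}\,\Omega_m(\xi,z),\qquad
\Omega_m(\xi,z)=\frac{m^2}{N^2z\theta^2}\,w\Big(\frac m{N\theta}\Big)\psi\Big(\frac{m\xi}{Nz\theta}\Big). \]
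On the support of $\Omega_m$, with $z\in[\frac12,5]$, we have $\theta\asymp1$ and hence $\xi\asymp1$. There $\Omega_m$ and $U\log\theta$ are bounded, together with all their derivatives in $\xi$ and $z$.

To separate $\theta$ from the functions $f_j$, we expand
\[ f_j(x\theta)=\theta^{it_j}\sum_{a\ge0}\frac{(iU\log\theta)^a}{a!}f_{j,a}(x),\qquad f_{j,a}(x)=\sum_{t\in W_j}\Big(\frac{t-t_j}U\Big)^ax^{it}. \]
Then $\sum_yY_m(y)-\int Y_m$ is $K$ times a sum, over $a,a'\ge0$, of forms as in Lemma~\ref{bilinear}. These have $q=m$, sequences $\alpha_n=b_nf_{1,a}(n/m)$ and $\alpha'_{n'}=\overline{b_{n'}f_{2,a'}(n'/m)}$, and weights
\[ \Omega=\Omega_m\,\theta^{i(t_1-t_2)}\frac{(iU\log\theta)^a(-iU\log\theta)^{a'}}{a!\,a'!},\qquad
\|\Omega\|_{C^3}\ll\Big(1+\frac{|t_1-t_2|}U\Big)^3\frac{O(1)^{a+a'}}{a!\,a'!}. \]
Lemma~\ref{ratios} applies to each $f_{j,a}$, uniformly in $a$. Summing over $m$ as before, and then over $a$ and $a'$, we obtain
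\begin{equation}\label{second}
\sum_{y\in\ZZ}Y(y)-\int Y(y)\,dy\lessapprox\Big(1+\frac{|t_1-t_2|}U\Big)^3B^2N^2U^{1/2}\big(|W_1||W_2|\big)^{1/2}.
\end{equation}
The proposition follows from \eqref{first} and \eqref{second}.
\end{proof}

\section{Proof of Theorem \ref{LVB}}\label{proofB}

Nothing in this section uses \eqref{GLH}.

\begin{prop}\label{ampl}
Assume \eqref{norm} with $T^{1/2}\le N\le T$, and let $1\le K\le T/N$. Then
\begin{equation}\label{amplbound}
|W|\lessapprox K+\Big(\frac T{K^2}\Big)^{2/3}+\frac{TN}{KV^2}+\frac{TN^{5/2}}{K^{1/2}V^4}+\frac{T^{2/3}N^{8/3}K^{1/2}}{V^4}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{LVB} assuming Proposition \ref{ampl}]
Suppose that $N\le T^{4/5}$, and take $K=(T^2/N)^{1/6}\le T/N$. The first two terms of \eqref{amplbound} are at most $T^{2/5}$, and the last two equal $T^{5/6}N^{31/12}V^{-4}$. If $V^2\le N^{3/2}K^{1/2}$, the third term is at most the fourth. Otherwise the fourth term exceeds $TN^4V^{-6}$, and we use \eqref{Hux} instead. In both cases
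\[ |W|\lessapprox T^{2/5}+N^2V^{-2}+T^{5/6}N^{31/12}V^{-4}. \]
If $N>T^{4/5}$, we apply this bound with $N^{5/4}$ in place of $T$.
\end{proof}

Fix $\varepsilon>0$. In proving the proposition we may assume that $|W|$ exceeds $T^\varepsilon$ times each of the first four terms of \eqref{amplbound}. Put
\[ X=T/K,\qquad M=X/N\ge1,\qquad\lambda=|W|V^2/N. \]
Since $K\le N$, our assumption gives
\begin{equation}\label{large}
\lambda\ge T^\varepsilon X,\qquad\lambda^2\ge T^{1+\varepsilon}|W|.
\end{equation}

\subsection{A truncated cubic trace}
Norms of functions on $(0,\infty)$ are taken with respect to $dx/x$. Let
\[ R(x)=|W|^{-1/2}\sum_{t\in W}x^{it},\qquad A=T^\varepsilon\big(K^{3/4}+X|W|^{1/2}/\lambda\big). \]
For $r=2,4$, let $\varrho_r(x)$ be the maximum of $|R(y)|$ over $|\log(y/x)|\le r/T$ if $|\log x|\le10+r$, and let $\varrho_r(x)=0$ otherwise. The inequality used in Lemma~\ref{ratios}, together with \eqref{Hilbert}, shows that $\|\varrho_r\|_2\ll1$.

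Fix a smooth $\omega:(0,\infty)\to[0,1]$ that equals $1$ for $|\log x|\le3$ and vanishes for $|\log x|\ge4$. Take a smooth nonnegative partition of unity $\eta_\nu(x)=\eta(T\log x-\nu)$, $\nu\in\ZZ$, with $\eta_\nu$ supported in $I_\nu=\{x:|T\log x-\nu|\le1\}$. With $R_\nu=\max_{I_\nu}|R|$, define
\[ f=\omega R\sum_{R_\nu\le A}\eta_\nu,\qquad\phi=\omega\sum_{R_\nu>A}R_\nu\eta_\nu. \]
The $j$th derivatives of $f$ and $\phi$ are $O_j(T^{j+1})$, and $f=\omega R$ wherever $\varrho_2\le A$. Since $\phi\le\varrho_2\mathbf 1_{\varrho_2>A}$, we also have
\begin{equation}\label{fprops}
|f|\le\min(\varrho_2,A),\qquad|\omega R-f|\le\phi,\qquad\|\phi\|_2\ll1,\qquad\|\phi\|_1\ll A^{-1}.
\end{equation}
Our substitute for the cubic trace is
\[ \cS=\sum_{u\in W}\sum_{y\in\ZZ}w\Big(\frac yX\Big)|F_u(y)|^2,\qquad
F_u(y)=\Big(\sum_{x\in\ZZ}-\int dx\Big)\,w\Big(\frac xX\Big)x^{-iu}f\Big(\frac xy\Big). \]

\begin{lem}\label{lower}
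We have $M\lambda^3\lessapprox|W|\,\cS$.
\end{lem}

\begin{proof}
Let $\ell$ run over the $\asymp M$ integers in $[M,2M)$, and consider
\[ \Sigma=|W|^{1/2}\sum_\ell\sum_{u\in W}\sum_{n\sim N}D(u)\ell^{iu}\,\overline{b_n}\,F_u(n\ell). \]
Since $w(n\ell/X)=1$, the Cauchy--Schwarz inequality and the divisor bound give
\begin{equation}\label{Sigma}
|\Sigma|^2\lessapprox M\cE\|b\|_2^2\,|W|\,\cS.
\end{equation}
On the support of $w(x/X)$ we have $\omega(x/n\ell)=1$. Summing first over $u$ and $n$, we therefore get
\[ \Sigma=\sum_\ell\Big(\sum_{x\in\ZZ}-\int dx\Big)\,w\Big(\frac xX\Big)g(x/\ell)\big(\overline{g(x/\ell)}-r_\ell(x)\big), \]
where $r_\ell(x)=|W|^{1/2}\sum_n\overline{b_n}\,(\omega R-f)(x/n\ell)$.

Let $\Sigma_0=\sum_\ell\sum_xw(x/X)|g(x/\ell)|^2$. Keeping only the terms $x=n\ell$ and using \eqref{Halasz}, we have
\begin{equation}\label{Sigma0}
\Sigma_0\gg M\cE^2\|b\|_2^{-2}\ge B^2M\lambda\cE\ge B^2X\lambda^2.
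\end{equation}
The corresponding integral is $O(MX\cE)$ by \eqref{Hilbert}, which is $o(\Sigma_0)$ by \eqref{large}.

To bound the terms containing $r_\ell$, put $\phi_*(x)=\phi(1/x)$. By the divisor bound and Poisson summation,
\[ \sum_\ell|r_\ell(x)|\lessapprox B|W|^{1/2}\sum_{y\in\ZZ}\phi_*(y/x)=B|W|^{1/2}x\sum_{k\in\ZZ}\widehat{\phi_*}(kx). \]
For $x\asymp X$ and any fixed $\delta>0$, the terms with $|k|>T^\delta K$ are negligible. We apply the Cauchy--Schwarz inequality to the remaining $k\ne0$. By the divisor bound and Parseval's identity, the sum over these $k$ and over integers $x\asymp X$ of $|\widehat{\phi_*}(kx)|^2$ is $\lessapprox\|\phi\|_2^2$. The same holds with an integral over $x$. Hence, by \eqref{fprops},
\[ \sum_\ell\Big(\sum_{x\in\ZZ}+\int dx\Big)\,w\Big(\frac xX\Big)|r_\ell(x)|^2\lessapprox B^2|W|\big(X^3A^{-2}+X^2K\big)\ll T^{-\varepsilon}B^2X\lambda^2. \]
This is also $o(\Sigma_0)$, so the Cauchy--Schwarz inequality gives $\Sigma=(1+o(1))\Sigma_0$. From \eqref{Sigma} and \eqref{Sigma0} we conclude that $|W|\cS\gtrapprox M\cE^3\|b\|_2^{-6}\ge M\lambda^3$.
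\end{proof}

\subsection{A trilinear estimate}
In this subsection $\frac12\le J\ll Q\le T^\varepsilon K$ and $\vartheta\in[\frac12,2]$. Put $P=Q/J$ and $\cP=[P/C,CP]$, where $C$ is a large constant. For $j\sim J$, $k,k'\sim Q$ and $p\in\cP$, we write
\[ p'=p+\vartheta,\qquad\xi=\frac{jp}k,\qquad\xi'=\frac{jp'}{k'},\qquad z=\frac{\xi'}\xi,\qquad
\langle G\rangle=\sum_{j\sim J}\sum_{k,k'\sim Q}\int_\cP G\,\frac{dp}p. \]
Note that $z$ does not depend on $j$. The first lemma is a form of the estimate for sums over affine maps in \cite[Section~9]{GM}.

\begin{lem}\label{affine}
Let $\phi_1,\phi_2\ge0$ be supported in a fixed compact subinterval of $(0,\infty)$ and have total variation $T^{O(1)}$. If $v_1,v_2$ are two different variables among $\xi,\xi',z$, then
\[ \langle\phi_1(v_1)\phi_2(v_2)\rangle\lessapprox Q^3\|\phi_1\|_1\|\phi_2\|_1+Q^2\|\phi_1\|_2\|\phi_2\|_2+1. \]
\end{lem}

\begin{proof}
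We have
\[ \frac{\xi'}\vartheta=\frac{k(\xi/\vartheta)+j}{k'},\qquad z=\frac{j(\vartheta/\xi)+k}{k'},\qquad\frac1z=\frac{-j(\vartheta/\xi')+k'}k. \]
Inversion, or dilation by $\vartheta$, changes the norms by bounded factors. By positivity it thus suffices to bound
\[ \sum_{1\le a,c\ll Q}\ \sum_{b\in\ZZ}\int\phi_1(x)\phi_2\Big(\frac{\pm ax+b}c\Big)dx=\sum_{1\le a,c\ll Q}c\sum_{m\in\ZZ}\widehat{\phi_1}(\mp am)\widehat{\phi_2}(cm). \]
The term $m=0$ gives the first part of the bound. The bound on the variation shows that $|m|$ beyond a suitable power of $T$ contributes $O(1)$. For the remaining $m$, the Cauchy--Schwarz inequality, the divisor bound and Parseval's identity give $\sum_m(\sum_a|\widehat{\phi_1}(am)|)^2\lessapprox Q\|\phi_1\|_2^2$. The same holds for $\phi_2$, and the lemma follows.
\end{proof}

The next lemma supplies the saving. It plays a bound for a trace against a lower bound for a multiplicity, in the manner of Sarnak and Xue \cite{SX}. We identify a kernel with its integral operator and write $\|\cdot\|_{S^q}$ for the Schatten norm. For H\"older's inequality and interpolation in these norms, see \cite[Chapter~2]{Simon}.

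\begin{lem}\label{curves}
Let $\cF\ge0$ be a smooth function on $(0,\infty)^2$ supported where $x,y\asymp1/J$. Suppose that $(x\partial_x)^a(y\partial_y)^b\cF\ll_{a,b}T^{a+b+O(1)}$ for all $a,b\ge0$. Suppose also that, as an operator on $L^2(dx/x)$ and for some $\Xi\ge1$,
\[ \|\cF\|_{S^1}\ll J,\qquad\|\cF\|_{S^2}^2\lessapprox J\Xi,\qquad\iint\cF\,\frac{dx\,dy}{xy}\lessapprox\Xi. \]
Then
\[ \sum_{k,k'\sim Q}\int_\cP\cF\Big(\frac pk,\frac{p'}{k'}\Big)\frac{dp}p\lessapprox Q^2\Xi+Q^{5/2}. \]
\end{lem}

\begin{proof}
Let $w_1\in C_c^\infty((0,\infty))$ be a fixed majorant of the indicator function of $[1/C,C]$. Write $\cF(x,y)=\iint\widetilde\cF(\tau,\tau')x^{i\tau}y^{-i\tau'}d\tau\,d\tau'$. The Schatten norms of $\widetilde\cF$ are those of $\cF$ up to a constant factor, and $\widetilde\cF\lessapprox\Xi$ pointwise. Since $\cF\ge0$, the sum in the lemma is at most
\begin{equation}\label{spectral}
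Q^2\iint\widetilde\cF(\tau,\tau')\,Z(\tau)E(\tau,\tau')\overline{Z(\tau')}\,d\tau\,d\tau',
\end{equation}
where
\[ Z(\tau)=\frac1Q\sum_kw\Big(\frac kQ\Big)k^{-i\tau},\qquad E(\tau,\tau')=\int w_1\Big(\frac pP\Big)p^{i\tau}(p+\vartheta)^{-i\tau'}\frac{dp}p. \]
As a function of $\log p$, the function $\log(p+\vartheta)$ has first derivative $\asymp1$ and second derivative $\asymp1/P$. This has three consequences. By Plancherel's theorem, $E$ is a bounded operator on $L^2(\RR)$. By integration by parts, $E\ll(1+|\tau|+|\tau'|)^{-3}$ unless $1+|\tau|\asymp1+|\tau'|$. By the second derivative test, $E\ll(P/|\tau'|)^{1/2}$.

The first of these bounds \eqref{spectral} by $O(Q^2J)$. We may thus assume that $Q\ge T^\delta$, where $\delta>0$ is arbitrarily small and fixed.

We always have $Z\ll1$, and Poisson summation gives $Z(\tau)\ll(1+|\tau|)^{-3}$ for $|\tau|\le Q$. Also $\int|E(\tau,\tau')|\,d\tau'\ll1+|\tau|$, and symmetrically. Hence the region $\min(|\tau|,|\tau'|)\le Q$ contributes $\lessapprox Q^2\Xi$ to \eqref{spectral}. So does the region where $|\tau|$ and $|\tau'|$ are not comparable. The region $\max(|\tau|,|\tau'|)>T^2$ is negligible. There remain $O(\log T)$ boxes $|\tau|\sim U$, $|\tau'|\sim U'$ with $U\asymp U'$ and $Q\le U\le T^2$.

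Given such a box, define $r\ge2$ by $Q^{r-1}\le U<Q^r$, and put $q=2r-1$. Note that $r\ll_\delta1$. The mean value theorem gives $\int_{|\tau|\ll U}|Z|^{2r-2}\lessapprox UQ^{1-r}$ and $\int_{|\tau|\ll U}|Z|^{2r}\lessapprox1$. Therefore
\[ \int_{|\tau|\ll U}|Z(\tau)|^q\,d\tau\lessapprox(UQ^{1-r})^{1/2}. \]
Let $Z_1,Z_2$ be any functions supported on the two sides of the box. The kernel $Z_1(\tau)E(\tau,\tau')Z_2(\tau')$ has operator norm $\ll\|Z_1\|_\infty\|Z_2\|_\infty$ and $S^2$ norm $\ll(P/U)^{1/2}\|Z_1\|_2\|Z_2\|_2$. By bilinear interpolation its $S^q$ norm is $\ll(P/U)^{1/q}\|Z_1\|_q\|Z_2\|_q$. For the restrictions of $Z$ and $\overline Z$, this is $\lessapprox(PQ^{1-r})^{1/q}$.

For the dual exponent $q'$ we have
\[ \|\cF\|_{S^{q'}}\le\|\cF\|_{S^1}^{1-2/q}\|\cF\|_{S^2}^{2/q}\lessapprox J^{1-2/q}(J\Xi)^{1/q}. \]
Since $PJ=Q$ and $J\ll Q$, H\"older's inequality shows that the box contributes
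\[ \lessapprox Q^3(\Xi Q^{-r})^{1/q}=Q^{5/2}(\Xi Q^{-1/2})^{1/q}\le Q^{5/2}+Q^2\Xi.\qedhere \]
\end{proof}

\begin{lem}\label{trilinear}
Let $\Xi=T^\varepsilon K^{1/2}$, and let $\Theta(x,y)=\sum_{j\sim J}\gamma_jf(jx)\overline{f(jy)}$ with $|\gamma_j|\le1$. Then
\[ \sum_{k,k'\sim Q}\int_\cP|R(z)|\,\Big|\Theta\Big(\frac pk,\frac{p'}{k'}\Big)\Big|\frac{dp}p\lessapprox Q^2A+Q^{5/2}\Xi^{1/2}. \]
\end{lem}

\begin{proof}
Note that $A\ge Q^{3/4}$, so that $a=Q/A$ satisfies $a\ll A$. Put
\[ \varrho_0=\min(\varrho_4,A),\qquad\varrho_-=\min(\varrho_4,a),\qquad\varrho_+=\varrho_4-\varrho_-. \]
These functions have bounded $L^2$ norms, and $\|\varrho_+\|_1\ll1/a$, $\|\varrho_-^2\|_2\ll a$, $\|\varrho_0^2\|_2\ll A$. For any two different variables $v_1,v_2$ among $\xi,\xi',z$, Lemma~\ref{affine} gives
\begin{equation}\label{pairs}
\begin{gathered}
\langle\varrho_+(v_1)\varrho_0(v_2)^2\rangle\lessapprox Q^2A,\qquad a\langle\varrho_+(v_1)\varrho_+(v_2)\rangle\lessapprox Q^2A,\\
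\langle\varrho_-(v_1)^2\varrho_0(v_2)^2\rangle\lessapprox Q^3.
\end{gathered}
\end{equation}
Where $\Theta\ne0$ we have $|\log z|\le8$, and so $|R(z)|\le\varrho_+(z)+\varrho_-(z)$. Since $|f(\xi)f(\xi')|\le\varrho_0(\xi)^2+\varrho_0(\xi')^2$, the first bound in \eqref{pairs} disposes of $\varrho_+(z)$. We may therefore replace $|R(z)|$ by $\varrho_-(z)$.

For $r=2,4$, set $\mu_r(x)=J+\sum_{j\sim J}\min(\varrho_r(jx),A)^2$. As $|d\log z/d\log p|\gg1/P$, we have $\int_\cP\varrho_-(z)^2\,dp/p\ll P$. Together with the third bound in \eqref{pairs}, this gives
\begin{equation}\label{Ibound}
\sum_{k,k'\sim Q}\int_\cP\varrho_-(z)^2\big(\mu_4(p/k)+\mu_4(p'/k')\big)\frac{dp}p\lessapprox Q^3.
\end{equation}

Call $(k,k',p)$ \emph{heavy} if $\mu_4(p/k)$ or $\mu_4(p'/k')$ exceeds $A^2$. For heavy triples we use
\[ |f(\xi)f(\xi')|\le\varrho_+(\xi)\varrho_+(\xi')+\varrho_-(\xi)\varrho_0(\xi')+\varrho_0(\xi)\varrho_-(\xi'). \]
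The first product contributes $\lessapprox Q^2A$, by \eqref{pairs} and $\varrho_-(z)\le a$. By \eqref{Ibound} we have $\langle\varrho_-(z)^2\mathbf 1_{\rm heavy}\rangle\lessapprox JQ^3A^{-2}$. The Cauchy--Schwarz inequality and \eqref{pairs} then bound the contribution of the other two products by $\lessapprox Q^{7/2}A^{-1}\le Q^2A$.

For the remaining triples we construct a smooth weight. Let $m_\nu=\sup_{I_\nu}\mu_2$ and
\[ \beta=\sum_{m_\nu\le A^2}m_\nu^{-1/4}\eta_\nu,\qquad\cF(x,y)=\beta(x)^2\beta(y)^2|\Theta(x,y)|^2. \]
For $x\in I_\nu$ we have $\mu_2(x)\le m_\nu\le\mu_4(x)$. Thus $\beta\le\mu_2^{-1/4}$ everywhere, and $\beta\ge\mu_4^{-1/4}$ wherever $\mu_4\le A^2$. By the Cauchy--Schwarz inequality and \eqref{Ibound}, the triples that are not heavy contribute
\[ \lessapprox Q^{3/2}\bigg(\sum_{k,k'\sim Q}\int_\cP\cF\Big(\frac pk,\frac{p'}{k'}\Big)\frac{dp}p\bigg)^{1/2}. \]
Since $Q^{11/4}\le Q^2A$, it is enough to check that Lemma~\ref{curves} applies.

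The support and derivative conditions are clear. Expanding $|\Theta|^2$ expresses $\cF$ as a sum of operators of rank one, and so
\[ \|\cF\|_{S^1}\le\int\beta(x)^4\Big(\sum_{j\sim J}|f(jx)|^2\Big)^2\frac{dx}x\le\int\sum_{j\sim J}|f(jx)|^2\frac{dx}x\ll J. \]
Define $\Theta_0$ like $\Theta$, with $\omega R$ in place of $f$. If $\beta(x)\ne0$, then $\mu_2(x)\le A^2$, so $\varrho_2(jx)<A$ and $f(jx)=(\omega R)(jx)$ for every $j\sim J$. Hence $\Theta=\Theta_0$ wherever $\cF\ne0$. As $\beta^4\le1/J$ and $|\Theta(x,y)|^2\le\mu_2(x)\mu_2(y)$, we get
\[ \cF\le J^{-1}|\Theta_0|^2,\qquad\cF^2\le|\Theta_0|^2. \]
It remains to show that $\|\Theta_0\|_2^2\lessapprox J\Xi$.

The Mellin transform $G(\tau)=\int(\omega R)(x)x^{-i\tau}dx/x$ satisfies $|G(\tau)|^2\ll|W|^{-1}\sum_{t\in W}(1+|\tau-t|)^{-2}$. By Plancherel's theorem,
\[ \|\Theta_0\|_2^2\ll\iint|G(\tau)G(\tau')|^2\Big|\sum_{j\sim J}\gamma_jj^{i(\tau-\tau')}\Big|^2d\tau\,d\tau'\ll\sup_{v\in\RR}\frac1{|W|^2}\sum_{t,t'\in W}\Big|\sum_{j\sim J}\gamma_jj^{i(t-t'+v)}\Big|^2. \]
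A theorem of Heath-Brown \cite{HB} (see also \cite[Theorem~1.6]{GM}) states that, for $Y\le T^{O(1)}$ and coefficients $a_n\lessapprox1$,
\[ \sum_{t,t'\in W}\Big|\sum_{n\sim Y}a_nn^{i(t-t')}\Big|^2\lessapprox|W|^2Y+|W|Y^2+|W|^{5/4}T^{1/2}Y. \]
We apply it to the square of the sum over $j$ and use the Cauchy--Schwarz inequality. This gives
\[ \|\Theta_0\|_2^2\lessapprox J\big(1+J|W|^{-1/2}+T^{1/4}|W|^{-3/8}\big)\ll J\Xi, \]
because $|W|\ge K$ and $|W|\ge(T/K^2)^{2/3}$.
\end{proof}

\subsection{Proof of Proposition \ref{ampl}}
By Poisson summation,
\[ F_u(y)=\sum_{k\ne0}\int w\Big(\frac xX\Big)x^{-iu}f\Big(\frac xy\Big)e(kx)\,dx. \]
The terms with $|k|>T^\varepsilon K$ are negligible. We split the others by sign and into dyadic ranges, and we remove $w(x/X)$ by Mellin inversion. By Minkowski's inequality it suffices to bound
\[ \cS'=\sum_{u\in W}\sum_{y\in\ZZ}w\Big(\frac yX\Big)\Big|\sum_{k\sim Q}\int x^{-i(u+v)}f\Big(\frac xy\Big)e(\pm kx)\,dx\Big|^2, \]
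uniformly for $v\in\RR$ and $\frac12\le Q\le T^\varepsilon K$. Put $x=y\xi$, open the square, and apply Poisson summation in $y$. With $w_2(y)=y^2w(y)$ we get $\cS'=\sum_{j\in\ZZ}S_j$, where
\[ S_j=X^3\sum_{k,k'\sim Q}\iint f(\xi)\overline{f(\xi')}\sum_{u\in W}\Big(\frac{\xi'}\xi\Big)^{i(u+v)}\widehat{w_2}\big({\mp X}(k\xi-k'\xi'+j)\big)\,d\xi\,d\xi'. \]

For $j=0$ we take $k\xi$ and $k'\xi'$ as new variables. The inequality $2|z_1z_2|\le|z_1|^2+|z_2|^2$ gives
\[ S_0\ll X^2\int\sum_{u\in W}\Big|\sum_{k\sim Q}\frac{f(p/k)}kk^{i(u+v)}\Big|^2dp. \]
As in \cite[Lemma~3.3]{WL}, we insert the factor $|D(u)|^2V^{-2}\ge1$. The resulting Dirichlet polynomial has length $O(T^{1+\varepsilon})$, so the mean value theorem and the divisor bound yield
\[ S_0\lessapprox X^2T^{1+\varepsilon}NV^{-2}\int\sum_{k\sim Q}\frac{|f(p/k)|^2}{k^2}\,dp\ll X^2T^{1+\varepsilon}NV^{-2}. \]

Since $S_{-j}=\overline{S_j}$, it remains to treat $j>0$. These terms are negligible unless $j\ll Q$. For $j\sim J$, substitute $\xi=jp/k$ and $\xi'=j(p+\vartheta)/k'$. The Jacobian is $j^2/(kk')$,and the argument of $\widehat{w_2}$ becomes $\mp Xj(1-\vartheta)$. The range $|\vartheta-1|>\frac12$ is therefore negligible, and the support of $f$ confines $p$ to $\cP$.

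For fixed $\vartheta$, the factor $j^2\widehat{w_2}(\mp Xj(1-\vartheta))$ depends only on $j$ and is $\ll J^2(1+XJ|1-\vartheta|)^{-2}$. The sum over $u$ does not depend on $j$ and has modulus $|W|^{1/2}|R(z)|$. Hence Lemma~\ref{trilinear} gives
\[ \sum_{j\sim J}S_j\lessapprox X^3\cdot\frac{J^2}{Q^2}\cdot\frac1{XJ}\cdot\frac QJ\,|W|^{1/2}\big(Q^2A+Q^{5/2}\Xi^{1/2}\big)\ll T^{O(\varepsilon)}X^2|W|^{1/2}KA. \]
Now $|W|^{1/2}KA=T^\varepsilon(K^{7/4}|W|^{1/2}+TNV^{-2})$. Combining these bounds with Lemma~\ref{lower}, we arrive at
\[ \frac{M|W|^3V^6}{N^3}\lessapprox T^{O(\varepsilon)}X^2\Big(\frac{TN|W|}{V^2}+K^{7/4}|W|^{3/2}\Big). \]
As $X^2/M=TN/K$, the two terms on the right lead to the last two terms of \eqref{amplbound}. Since $\varepsilon$ is arbitrary, the proposition follows. \qed

\section{Proof of Theorem \ref{main}}\label{mainproof}

The function $N_L(\sigma,T)$ is nonincreasing in $\sigma$, and the exponents claimed are continuous. It therefore suffices to treat each fixed $\sigma$. At $\sigma=\frac12$ we use $N_L(\frac12,T)\ll T\log T$ \cite[Section~4.2]{C}.

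For $\sigma>\frac12$, put $\delta=2\sigma-1$ and take $N=T^\nu$ and $W$ from Proposition~\ref{detect}. If $N\notin[T^{1/2},T]$, then \eqref{MV} or \eqref{MV2} gives $|W|\lessapprox T^{2-2\sigma}$, which suffices for both parts. So assume that $\frac12\le\nu\le1$. Then $N^2V^{-2}$ and $TN^2V^{-4}$ are at most $T^{2-2\sigma}=T^{1-\delta}$, and \eqref{MV} reads
\begin{equation}\label{MVnu}
|W|\lessapprox T^{1-\nu\delta}.
\end{equation}

For part (a), Theorem~\ref{LVA} gives
\[ |W|\lessapprox T^{1-\delta}+T^{1/2+\nu(1-2\delta)}. \]
If $\delta\ge\frac12$, the second exponent is largest at $\nu=\frac12$, where it equals $1-\delta$. If $\delta\le\frac12$, we eliminate $\nu$ using \eqref{MVnu}:
\[ \min\big(1-\nu\delta,\ \tfrac12+\nu(1-2\delta)\big)\le\frac{(1-2\delta)(1-\nu\delta)+\delta\big(\frac12+\nu(1-2\delta)\big)}{1-\delta}=\frac{5-6\sigma}{4-4\sigma}. \]
This proves (a), since for $\frac12\le\sigma\le\frac34$ we have
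\[ \alpha(\sigma)=\frac94-\frac{(3\sigma-2)^2}{4(1-\sigma)^2}\in\Big[2,\frac94\Big]. \]

For part (b), we must show that $|W|\lessapprox T^{\frac{20}{17}(1-\delta)}$. If $\nu\le\frac{10}{17}$, this follows from \eqref{MV2}. Suppose that $\nu\ge\frac{10}{17}$. If $\delta\le\frac3{10}$, then \eqref{MVnu} suffices. If $\delta\ge\frac47$, then \eqref{Jut} and $\nu>\frac7{12}$ give
\[ |W|\lessapprox T^{1-\delta}+T^{\frac{25}{18}-\frac{14}9\delta}+T^{\frac92-7\delta}\ll T^{\frac76(1-\delta)}, \]
and $\frac76<\frac{20}{17}$.

In the remaining range $\frac3{10}\le\delta\le\frac47$, Theorem~\ref{LVB} gives
\[ |W|\lessapprox T^{\frac76(1-\delta)}+T^{\nu(\frac{13}8-2\delta)}+T^{\frac56+\nu(\frac7{12}-2\delta)}. \]
The last exponent decreases with $\nu$ and equals $\frac{20}{17}(1-\delta)$ at $\nu=\frac{10}{17}$. If the middle term dominates, we again use \eqref{MVnu}:
\[ \min\big(1-\nu\delta,\ \nu(\tfrac{13}8-2\delta)\big)\le\frac{13-16\delta}{13-8\delta}\le\frac76(1-\delta). \]
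The final inequality is equivalent to $56\delta^2-51\delta+13\ge0$, which holds because the discriminant is negative. This proves Theorem~\ref{main}, and with it Theorems~\ref{mainA} and~\ref{mainB}. \qed

\section{Remarks on the Density Hypothesis}\label{limits}

The exponent $9/4$ is attained only at $\sigma=2/3$, for polynomials of length $N=T^{3/4}$. There \eqref{MV} and Theorem~\ref{LVA} both allow $|W|=T^{3/4}$.

An example of Bourgain \cite{Bourgain} shows why this case is hard. Let $T^{1/2}\le N\le T$ with $N$ an integer, and let the $c_n$ be constant on an interval $(N,N+cNT^{-1/2}]$, where $c>0$ is small, and zero elsewhere. Normalize so that $\sum|c_n|^2=N$. The polynomial has size $V\asymp NT^{-1/4}$ whenever $t\in[0,T]$ lies within $T^{1/2}$ of a multiple of $2\pi N$. Thus
\[ |W|\asymp T^{3/2}N^{-1}\asymp T^{1/2}N^3V^{-4}. \]
At $N=T^{3/4}$ this gives $V\asymp N^{2/3}$ and $|W|\asymp T^{3/4}$.

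Consequently, no large values estimate that is valid for all coefficients with $\sum|c_n|^2\le N$ can lower the exponent $9/4$ through Proposition~\ref{detect}. The example has a large fourth moment, so it does not show that Theorem~\ref{LVA} is sharp under \eqref{setting}. Further progress by this route would have to make stronger use of the way the coefficients are spread out, or of their arithmetic origin.

\begin{thebibliography}{99}

\bibitem{Alp} L. Alp\"oge, Lean formalization of a proof of the Riemann Hypothesis for $\zeta(s)$ and for Dirichlet $L$-functions, with an accompanying note, announced 20 November 2026. For an exposition see \emph{The Alp\"oge--Claude proof of the Riemann hypothesis}, arXiv:2612.09198.

\bibitem{Ask} L. Askianakis, \emph{Recombining earlier mathematics in an AI-assisted proof: the Alp\"oge--Claude Lean proof of the Riemann hypothesis}, arXiv:2612.00887.

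\bibitem{Bourgain} J. Bourgain, \emph{Remarks on Montgomery's conjectures on Dirichlet sums}, in Geometric Aspects of Functional Analysis (1989--90), Lecture Notes in Math. 1469, Springer, 1991, 153--165.

\bibitem{CDV} B. Chen, G. Debruyne and J. Vindas, \emph{On the density hypothesis for $L$-functions associated with holomorphic cusp forms}, arXiv:2310.14797.

\bibitem{C} C. H. Cossaboom, \emph{Zero density estimates for $\GL_2$ automorphic $L$-functions}, arXiv:2609.27715.

\bibitem{GM} L. Guth and J. Maynard, \emph{New large value estimates for Dirichlet polynomials}, Ann. of Math. (2) \textbf{203} (2026), 623--675.

\bibitem{HB} D. R. Heath-Brown, \emph{A large values estimate for Dirichlet polynomials}, J. Lond. Math. Soc. (2) \textbf{20} (1979), 8--18.

\bibitem{Huxley} M. N. Huxley, \emph{On the difference between consecutive primes}, Invent. Math. \textbf{15} (1972), 164--170.

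\bibitem{Ivic} A. Ivi\'c, \emph{On zeta-functions associated with Fourier coefficients of cusp forms}, in Proceedings of the Amalfi Conference on Analytic Number Theory, Universit\`a di Salerno, 1992, 231--246.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, American Mathematical Society, 2004.

\bibitem{Jutila} M. Jutila, \emph{Zero-density estimates for $L$-functions}, Acta Arith. \textbf{32} (1977), 55--62.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. Lond. Math. Soc. (2) \textbf{8} (1974), 73--82.

\bibitem{Pintz} J. Pintz, \emph{A consequence of the classical Lindel\"of Hypothesis for the density of zeros of general Dirichlet series}, arXiv:2611.34587.

\bibitem{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991), 207--227.

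\bibitem{Sch} E. Schiller, \emph{Does a trivially true predicate invalidate a kernel-checked proof? An independent build and dependency audit of the Alp\"oge Lean archive for the Riemann Hypothesis}, arXiv:2611.37492.

\bibitem{Simon} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Math. Surveys Monogr. 120, American Mathematical Society, 2005.

\bibitem{Sono} K. Sono, \emph{Criteria for the quasi-Riemann hypothesis for automorphic $L$-functions}, arXiv:2612.41354.

\bibitem{WL} T.-Z. Wang and X. Li, \emph{Short Dirichlet polynomials and exponential sums over primes in number fields}, arXiv:2612.30274.

\end{thebibliography}

\end{document}
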